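\documentclass[a4paper,11pt]{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\M}{\ca M}
\newcommand{\Mbar}{\overline{\ca M}}
\newcommand{\Xbar}{\overline X}
\newcommand{\Ht}{\widetilde H}
\newcommand{\Car}{\mathsf C}
\newcommand{\q}{\mathbf q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{fact}[definition]{Fact}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title[Stable cohomology of moduli of torsors of order $p$]{The stable cohomology of moduli of torsors of order $p$ in characteristic $p$}
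\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group scheme of order $p$ over an algebraically closed field of characteristic $p$. We show that the moduli stack of smooth curves of genus $g$ with a nontrivial $G$-torsor has the same $\ell$-adic cohomology as $\M_g$ in a range of degrees which grows with $g$. We deduce Harer stability and the Madsen--Weiss theorem for these stacks. The proof is by degeneration to torsors on nodal curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{1. Moduli of torsors.}
Let $k$ be an algebraically closed field and $G$ a finite commutative $k$-group scheme. By a theorem of Raynaud, relative $G$-torsors on a family of smooth curves correspond to homomorphisms from the Cartier dual $G^D$ to the Jacobian $\ca J$. Pointed curves with a nontrivial $G$-torsor are therefore parametrized by the stack
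\[
\M_{g,n}(G)=\ca Hom(G^D,\ca J)\setminus\{0\}\longrightarrow \M_{g,n}.
\]
Mehidi and Poiret \cite{MP} extend Raynaud's description to log torsors on nodal curves, and propose to study torsors on smooth curves by degenerating them. In this paper we use such degenerations to compute cohomology.

In characteristic $0$, the low-degree cohomology of $\M_{g,n}(G)$ is known through topology. The cohomology of $\M_g$ stabilizes as $g$ grows \cite{Harer}, and its limit is a polynomial ring on the classes $\kappa_j$ \cite{MW}. Putman \cite[Theorem A]{Putman} proved that level structures do not change the rational cohomology in degree $i$ when $g\geq 2i^2+7i+2$. The case $i=1$ is due to Hain \cite{Hain}. These results specialize to characteristic $p$ when the level is prime to $p$.\\

\noindent\textbf{2. Torsors of order $p$.}
Suppose from now on that $k$ has characteristic $p>0$. There are three group schemes of order $p$ over $k$, and for none of them is $\M_{g,n}(G)\to\M_{g,n}$ a covering space. For $\bb Z/p\bb Z$ and $\mu_p$, the generic degree is $p^g-1$ instead of $p^{2g}-1$, and the fibres shrink with the $p$-rank of the curve. For $\alpha_p$, the image is the non-ordinary locus and the fibres have varying positive dimension. We show that the stable cohomology is nevertheless the same as in characteristic $0$.

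\begin{theorem}[Corollary \ref{cor:main}]\label{thm:intro}
Let $G$ be $\bb Z/p\bb Z$, $\mu_p$ or $\alpha_p$, and let $\ell\neq p$ be a prime. For all $i,n\geq 0$ and $g\geq 5p^4(i+2)^2$, the pullback
\[
H^i(\M_{g,n},\bb Q_\ell)\longrightarrow H^i(\M_{g,n}(G),\bb Q_\ell)
\]
is an isomorphism. In particular, in these degrees the cohomology of $\M_{g,n}(G)$ is independent of $g$, and agrees with the polynomial ring $\bb Q_\ell[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]$.
\end{theorem}

The prime $2$ is allowed, so this covers the moduli of \'etale double covers in characteristic $2$. For $\bb Z/p\bb Z$ and $\mu_p$, the case $i=0$ follows from Ekedahl's theorem on $p$-adic monodromy \cite{Ekedahl}, see also \cite{AP}. We know of no earlier result in positive degree.

The Cohen--Lenstra heuristics, in the form of \cite{CEZB}, predict that a random Jacobian over a finite field of characteristic $p$ has on average two rational points killed by $p$. Ekedahl's theorem gives this up to an error $O(q^{-1/2})$. We obtain it up to any power of $q$.

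\begin{corollary}\label{cor:count}
Fix $i\geq0$ and $g\geq 5p^4(i+2)^2$, and let $q$ range over the powers of $p$. The average of $\#\ca J_C(\bb F_q)[p]$ over the curves $C\in\M_g(\bb F_q)$, weighted by $1/\#\operatorname{Aut}C$, is $2+O_{g,p}(q^{-(i+1)/2})$.
\end{corollary}

\noindent\textbf{3. Log torsors.}
Even for $n=0$, our induction needs the Kummer log flat $\mu_p$-torsors of \cite{MP}, which may ramify at nodes. Normalizing such a node gives a torsor ramified at two marked points. We thus also prove the following.

\begin{theorem}[Corollary \ref{cor:main}]\label{thm:introlog}
Let $c_1,\dots,c_n$ be integers with sum $0$, not all divisible by $p$. The conclusion of Theorem \ref{thm:intro} holds for the stack of smooth pointed curves $(C,P_1,\dots,P_n)$ with a $p$-th root of $\ca O(\sum c_jP_j)$ in the Jacobian.
\end{theorem}

\noindent\textbf{4. The method.}
A \emph{nodal tail} of a stable curve is an unmarked nodal cubic which meets the rest of the curve in one point. The proof has three parts.

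We first prove a Lefschetz theorem: for suitable constructible complexes on $\Mbar_{g,n}$, cohomology of low degree is detected on the curves with a nodal tail (Theorem \ref{thm:lefschetz}). It rests on the fact that the bundle of Frobenius splittings over $\M_{g,1}$ has affine total space, and on the affineness of Ekedahl--Oort strata.

Next, we show that the moduli of torsors is cohomologically locally trivial along two kinds of boundary strata: nodes where the torsor ramifies, and nodal tails on which it is trivial (Proposition \ref{prop:local}). Together with the Lefschetz theorem, this implies that a class of least degree which does not come from $\M_{g,n}$ is detected on curves with many tails of the second kind.

Finally, we compare trivial and nontrivial tails by moving both to a supersingular elliptic curve (Lemma \ref{lem:difference}). Near a curve with many nontrivial tails, every class of low degree comes from $\M_{g,n}$, and the theorem follows.\\

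\noindent\textbf{5. Related work.}
The induction on handles with trivial level structure follows the pattern of \cite{Putman}, with Theorem \ref{thm:lefschetz} in place of the connectivity of a complex of tori. We do not use Putman's theorem, but we do use Harer's. Detecting cohomology on the boundary by a bound on cohomological dimension is the method of Arbarello and Cornalba \cite{AC}. Our bound is a weak form of the one predicted by Looijenga's conjecture on affine coverings of $\M_g$, see \cite{RV}. Degeneration to supersingular tails is standard in the study of $p$-rank strata \cite{FvdG,AP}. Deforming a curve by regluing is the classical Schiffer variation, see \cite{BS}. Compactifications of moduli of wild covers are studied in \cite{AR,Hippold}. We work instead with a naive singular model.

\section*{Notation}

Stacks are Deligne--Mumford stacks of finite type over $k$. We put $\Lambda=\overline{\bb Q}_\ell$. Complexes are bounded constructible complexes of $\Lambda$-sheaves, and cohomology has coefficients in $\Lambda$ unless specified otherwise. We call a stack \emph{affine} if it has an affine coarse space. The \emph{corank} of a stable curve is its genus minus the $p$-rank of its generalized Jacobian. It is the sum of the coranks of the components of its normalization.

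\section{Background}

\subsection{Torsors and differential forms}

For a family of stable curves $C/S$, let $\Car\colon F_*\omega_{C/S}\to\omega_{C^{(p)}/S}$ be the Cartier operator, i.e.\ the trace of the relative Frobenius. It extends to forms with simple poles at marked points. We write $w^{(p)}$ for the base change of a form $w$ to $C^{(p)}$. In a local coordinate, if $w=\sum b_jt^j\,dt/t$, then
\[
\Car w=\sum b_{pj}\,t^j\,dt/t,\qquad w^{(p)}=\sum b_j^p\,t^j\,dt/t.
\]
On a smooth affine curve, $\Car$ is surjective and its kernel consists of the exact forms.

We fix $a\in\{0,1\}$. The value $0$ will correspond to $\alpha_p$, and the value $1$ to $\mu_p$.

\begin{definition}
A \emph{type} is a pair $(g,c)$, where $g\geq2$ and $c\in\bb F_p^n$ has sum $0$, for some $n\geq1$. If $a=0$, we require $c=0$. We write $|c|$ for the number of nonzero entries of $c$, and $d=3g-3+n$. Let
\[
\bar\pi\colon\Xbar_{g,c}\to\Mbar_{g,n}
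\]
be the stack of stable curves with a section $w$ of $\omega(\sum P_j)$ which has residues $c_j$ and satisfies $\Car w=a\,w^{(p)}$. Let $\pi\colon X_{g,c}\to\M_{g,n}$ be the open substack where the curve is smooth and $w\neq0$. We denote by $\ca G$ and $K$ the derived direct images of $\Lambda$ along $X_{g,c}\hookrightarrow\Xbar_{g,c}$ and $\M_{g,n}\hookrightarrow\Mbar_{g,n}$ respectively.
\end{definition}

The stack $\Xbar_{g,c}$ is cut out by $g$ equations in an affine bundle of rank $g$ over $\Mbar_{g,n}$. If $a=1$, it is finite and flat of degree $p^g$ over $\Mbar_{g,n}$. If $a=0$, it is a cone.

\begin{lemma}\label{lem:forms}
Up to a universal homeomorphism over $\M_{g,n}$, the stack $X_{g,0}$ is $\M_{g,n}(\alpha_p)$ if $a=0$ and $\M_{g,n}(\mu_p)$ if $a=1$. For $c\neq0$, the stack $X_{g,c}$ is likewise the stack of roots in Theorem \ref{thm:introlog}, for any lift of $c$ to integers with sum $0$.
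\end{lemma}

\begin{proof}
If $\operatorname{div}f=\sum c_jP_j-pD$, send $\ca O(D)$ to $df/f$. If $(v_{jj'})$ is a cocycle in $\ca O$ with $v_{jj'}^p=f_j-f_{j'}$, send its class to the form $(df_j)$. These constructions make sense in families, and are bijective on geometric points by Cartier's characterization of logarithmic and exact forms, cf.\ \cite[III.4.14]{Milne}. Before removing the zero sections, the first is a map between finite $\M_{g,n}$-stacks and the second is a homogeneous map of cones. So both are finite.
\end{proof}

\begin{remark}
For $a=1$ and $c=0$, the residues of $w$ at the nodes define a cycle with coefficients in $\bb F_p$ on the dual graph. This cycle plays the role of the tropical invariant of a log $\mu_p$-torsor in \cite{MP}.
\end{remark}

\begin{lemma}\label{lem:smooth}
The stack $X_{g,c}$ is smooth of dimension $d$. At any point, those values $w(P_j)$ with $c_j=0$ which vanish there form part of a system of local coordinates.
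\end{lemma}

\begin{proof}
Cover $C$ by affine opens $U,V$ such that $U\cap V$ contains no marked point and no zero of $w$. Given $\beta\in H^0(C^{(p)},\omega)$, choose regular forms $\beta_U,\beta_V$ with image $\beta$ under $\Car$. Their difference is an exact form $d\eta$. Reglue $U[\epsilon]$ and $V[\epsilon]$ along the vector field $\eta/w$, which changes $w$ by $\epsilon\,d\eta$. Then $w+\epsilon\beta_U$ and $w+\epsilon\beta_V$ glue to a form $\tilde w$ with $\Car\tilde w-a\tilde w^{(p)}=\epsilon\beta$. Hence the $g$ equations have independent differentials. By adding exact forms to $\beta_U$ and $\beta_V$ we can prescribe their values at the marked points, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:fourier}
The pullback $H^i(\M_{g,n})\to H^i(\M_{g,n}(G))$ is bijective for $G=\bb Z/p\bb Z$ if and only if it is bijective for $G=\mu_p$.
\end{lemma}

\begin{proof}
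Take $a=1$. The map $\varpi\colon\M_{g,n}(\bb Z/p\bb Z)\to\M_{g,n}$ is \'etale, and its sections are the nonzero classes $v\in H^1(C,\ca O)$ fixed by Frobenius. The Serre pairing $\langle v,w\rangle$ takes values in $\bb F_p$. On geometric fibres it is perfect, once the zero vectors are included. For a nontrivial character $\chi$ of $\bb F_p$, the Fourier transform $[v]\mapsto\chi(\langle v,-\rangle)-1$ is therefore an isomorphism $\varpi_!\Lambda\to\pi_!\Lambda$. Its composite with the trace $\pi_!\Lambda\to\Lambda$ is $-p^g$ times the trace of $\varpi$, as one checks over the dense ordinary locus. Since the three stacks are smooth, the pullbacks are Poincar\'e dual to the maps induced on $H^{2d-i}_c$ by these traces.
\end{proof}

\subsection{Depth of constructible complexes}

We say that a complex has \emph{depth at least $e$} if it lies in degrees $\geq e$ for the perverse $t$-structure. This condition is stable under extensions and direct summands, and the shift $[-1]$ raises depth by $1$. We use the following properties \cite[\S\S4.1, 4.2]{BBD}.
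\begin{enumerate}
\item[(D1)] Smooth pullback of relative dimension $r$ raises depth by $r$.
\item[(D2)] If the fibres of $f$ have dimension at most $r$, then $Rf_*$ lowers depth by at most $r$.
\item[(D3)] If $f$ is affine, then $Rf_!$ does not lower depth. Hence restriction to the complement of an affine open immersion lowers depth by at most $1$.
\item[(D4)] A complex of depth at least $e$ whose support has dimension at most $s$ lies in degrees $\geq e-s$ for the ordinary $t$-structure.
\end{enumerate}

If $a=0$, all the complexes that we consider on $\Xbar_{g,c}$ are $\bb G_m$-equivariant. For such complexes, the contraction principle \cite{Braden} identifies $R\bar\pi_*$ with $0^*$ and $R\bar\pi_!$ with $0^!$, where $0$ is the zero section. So for both values of $a$, the functor $R\bar\pi_*$ commutes with restriction to closed substacks.

\begin{lemma}\label{lem:depth}
The complex $R\pi_*\Lambda$ has depth at least $d-1$.
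\end{lemma}

\begin{proof}
For $a=1$ this follows from (D2). For $a=0$, let $\hat\pi$ be the restriction of $\bar\pi$ over $\M_{g,n}$. The constant sheaf on its source has depth at least $d$ by (D1) and (D3), so the same holds for $R\hat\pi_!\Lambda$. We conclude with the triangle $R\hat\pi_!\Lambda\to\Lambda\to R\pi_*\Lambda$ given by contraction.
\end{proof}

\subsection{Moduli of curves and abelian varieties}

We collect the other results that we quote.

\begin{fact}[\cite{Harer,Wahl,MW,Loo96}]\label{fact:harer}
Let $\M_{h,n}^m$ be the stack of smooth curves with $n+m$ marked points and nonzero tangent vectors at the last $m$. If $3i\leq2h-2$, the map $H^i(\M_{h+m,n})\to H^i(\M_{h,n}^m)$ given by attaching $m$ one-holed tori is an isomorphism. In degrees at most $(2g-2)/3$, the ring $H^*(\M_{g,n})$ is freely generated by the classes $\kappa_j$ and $\psi_j$.
\end{fact}

These statements pass to characteristic $p$ because $\Mbar_{g,n}$ is smooth and proper over $\bb Z$, with relative normal crossings boundary. The first map is then restriction to the punctured normal bundle of a boundary stratum.

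\begin{fact}[{\cite[Theorem 0.4]{Keel}}]\label{fact:keel}
In characteristic $p$, the cotangent line bundle $\psi_n$ on $\Mbar_{g,n}$ is semiample. It has positive degree on every complete curve which meets $\M_{g,n}$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.5]{Bhatt}}]\label{fact:bhatt}
If a $k$-scheme $Y$ is proper over an affine scheme of finite type, then $H^1(Y,\ca O)$ is killed by pullback along a finite surjection.
\end{fact}

\begin{fact}[\cite{FvdG,Loo95}]\label{fact:diaz}
Let $h\geq2$. The locus of corank $\nu$ in $\M_h$ has pure codimension $\nu$. Complete subvarieties of $\M_h$ have dimension at most $h-2$.
\end{fact}

\begin{fact}[{\cite{Oort}, \cite[Theorem C]{Boxer}, \cite{GK}}]\label{fact:eo}
The Ekedahl--Oort stratification extends to the minimal compactification $\ca A_g^*$, and its strata are affine. The corank is constant on each stratum. A stratum of corank $\nu$ has codimension at most $\nu(\nu+1)/2$.
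\end{fact}

\section{A Lefschetz theorem for nodal tails}

\subsection{Frobenius splittings}

\begin{proposition}\label{prop:splitting}
Let $h\geq2$ and $b=\lfloor(2h-2)/p\rfloor+1$. There is an affine bundle of rank $(p-1)b$ over $\M_{h,1}$ whose total space is affine.
\end{proposition}

\begin{proof}
Let $(C,P)$ be a smooth pointed curve and $\ca B=F_*\ca O_C/\ca O_{C^{(p)}}$. This is a subsheaf of $F_*\omega$, of rank $p-1$ and Euler characteristic $0$. Duality for $F$ gives an exact sequence
\[
0\to\ca B^\vee\to F_*\omega^{1-p}\xrightarrow{\operatorname{Tr}}\ca O_{C^{(p)}}\to0.
\]
Twist it by $mP^{(p)}$, where $m=2h-2+b$. The group $H^1(\ca B^\vee(mP^{(p)}))$ is dual to a subspace of $H^0(C,\omega^{1+p}(-pmP))$. It vanishes, since this line bundle has degree $2h-2-pb<0$. So, with $\ca L=\omega^{1-p}(pmP)$, the sections $s\in H^0(C,\ca L)$ such that $\operatorname{Tr}s=1$ form an affine bundle $\ca S\to\M_{h,1}$ of rank $(p-1)b$.

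Let $\ca N\to\Mbar_{h,1}$ be the total space of the tangent line at $P$. By Fact \ref{fact:keel}, it is proper over an affine scheme. Pull back the universal curve to $\ca N$ and blow up the marked point over the zero section. This gives a prestable family in which $P$ has trivial normal bundle, and whose fibres over the zero section are reducible. On every component of a fibre which does not contain $P$, the bundle $\omega$ has positive degree. All sections of $\ca L$ therefore vanish on these components. This has two consequences.

First, for large $r$, a section of $\ca L$ on a fibre is determined by its $r$-jet at $P$. So the linear $\ca N$-stack of sections of $\ca L$ is closed in the bundle of $r$-jets. The latter is an iterated extension of trivial bundles. By Fact \ref{fact:bhatt}, it becomes trivial over a scheme $\ca N'$ which is finite and surjective over $\ca N$.

Second, let $\ca S'$ be the scheme over $\ca N'$ of sections $s$ such that $\operatorname{Tr}s=1$ on the smooth locus of the fibre, which is a closed condition. Then $\ca S'$ only lies over irreducible fibres.

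By the first point, $\ca S'$ is proper over an affine scheme. A complete curve in $\ca S'$ would map onto a complete curve of irreducible stable curves in $\Mbar_{h,1}$, and would trivialize $\psi$, since it avoids the zero section of $\ca N$. This contradicts Fact \ref{fact:keel}, applied to the stratum $\M_{h-j,2j+1}$ containing its generic point. So $\ca S'$ is affine. The locus of smooth curves in $\ca S'$ is the complement of a locally principal closed subscheme, hence is affine too. It is finite and surjective over a $\bb G_m$-torsor on $\ca S$. That torsor is thus affine by Chevalley's theorem, and so is its quotient $\ca S$.
\end{proof}

\subsection{The excess of a stratum}

\begin{definition}
Let $S$ be a separated stack with quasi-projective coarse space. Its \emph{excess} $e(S)$ is the least $e\geq0$ such that, for every $Y$, direct image with compact supports along $S\times Y\to Y$ lowers depth by at most $e$.
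\end{definition}

\begin{lemma}\label{lem:excess}
\begin{enumerate}
\item Affine stacks have excess $0$, and $e(S\times S')\leq e(S)+e(S')$.
\item If $S'\to S$ is affine, then $e(S')\leq e(S)$. If it is an affine bundle of rank $r$, then $e(S)\leq e(S')+r$.
\item We have $e(S)\leq\dim S$. If $\dim S\leq\delta$ with $\delta\geq1$, and $S$ has no complete subvariety of dimension $\delta$, then $e(S)\leq\delta-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2) follow from (D1), (D3) and the formula $Rf_!f^*=(-r)[-2r]$ for an affine bundle $f$. For (3), we may pass to the coarse space. If $H\subset S$ is closed with affine complement, then $e(S)\leq e(H)+1$ by (D3). This gives the first claim by induction.

For the second, if $\delta=1$ then $S$ is affine. If $\delta\geq2$, choose a projective compactification whose boundary is a Cartier divisor, and a general, sufficiently ample divisor $H$ on it. Then $S\setminus H$ is affine. By Bertini's theorem, $H$ meets each component of dimension $\delta$ in an irreducible variety, and this variety meets the boundary. So $S\cap H$ satisfies the hypothesis for $\delta-1$.
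\end{proof}

Let $\M_{h,m}[\nu]\subset\M_{h,m}$ be the locus of corank $\nu$. Its open immersion in the locus of corank at least $\nu$ is affine. Indeed, the stack of linearly independent $(h-\nu)$-tuples in $H^1(C,\bb Z/p\bb Z)$ is affine over the latter, and is a finite \'etale cover of $\M_{h,m}[\nu]$. By (D3), restriction to $\M_{h,m}[\nu]$ thus lowers depth by at most $\nu$.

\begin{lemma}\label{lem:gain}
If $m\geq1$ and $(h,m)\neq(1,1)$, then $e(\M_{h,m}[\nu])\leq\dim\M_{h,m}[\nu]-\nu/p^2$.
\end{lemma}

\begin{proof}
We may assume $1\leq\nu\leq h$. If $h=1$, the stack is affine of positive dimension. If $h\geq2$, Fact \ref{fact:diaz} shows that it has dimension at least $2h-2$, and that its complete subvarieties have dimension at most $h-1$. So Lemma \ref{lem:excess}(3) settles the case $h\leq p^2$. If $h>p^2$, we use that the stack is affine over $\M_{h,1}$. By Proposition \ref{prop:splitting}, its dimension exceeds its excess by at least
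\[
2h-2-(p-1)b\ \geq\ (2h-2)/p-p+1\ \geq\ h/p.\qedhere
\]
\end{proof}

\subsection{Restriction to nodal tails}

Let $D\subset\Mbar_{g,n}$ be the closed locus of curves with a nodal tail, and $\sigma\colon\Mbar_{g,n}\to\ca A_g^*$ the Torelli map.

\begin{theorem}\label{thm:lefschetz}
Let $n,N\geq1$ and $g\geq4p^4N^2$. Let $\ca P$ be a complex on $\Mbar_{g,n}$ of depth at least $d-2N$, such that $R\sigma_*\ca P$ has depth at least $2g$. Then $H^i(\Mbar_{g,n},\ca P)\to H^i(D,\ca P)$ is injective for $i<N$.
\end{theorem}

\begin{proof}
Put $\nu=4p^2N$. Let $Z\subset\Mbar_{g,n}$ be the locus of corank at least $\nu$. Let $E$ be the locus of curves with at least $3N$ unmarked tails of genus one, smooth or nodal. Both are closed. We claim that $H^i_c(-,\ca P)$ vanishes for $i<N$ on each of
\[
\Mbar_{g,n}\setminus Z,\qquad Z\setminus E,\qquad E\setminus D.
\]
The first two vanishings show that restriction to $Z\cap E$, hence to $E$, is injective. The third then shows that restriction to $E\cap D$, hence to $D$, is injective.

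By Fact \ref{fact:eo} and (D3), $R\sigma_*\ca P$ has depth at least $2g-j$ on the union of the Ekedahl--Oort strata of codimension at least $j$. So its compactly supported cohomology on a stratum of codimension $j$ vanishes in degrees below $2g-j$. The strata of corank less than $\nu$ have $j\leq\nu(\nu-1)/2\leq2g-N$. This proves the first vanishing.

Stratify $Z\setminus E$ by the dual graph and the coranks of the components. Each stratum has a finite \'etale cover $S=\prod_v\M_{g_v,n_v}[\nu_v]$, on which $\ca P$ has depth at least $\dim S-2N$. We have $\sum\nu_v\geq\nu$, and fewer than $3N$ vertices have $(g_v,n_v)=(1,1)$. By Lemma \ref{lem:gain},
\[
\dim S-e(S)\geq(\nu-3N)/p^2\geq3N,
\]
so $H^i_c(S,\ca P)=0$ for $i<N$.

Finally, stratify $E\setminus D$ by the dual graph. Each cover $S=\prod_v\M_{g_v,n_v}$ has at least $3N$ factors $\M_{1,1}$. These are affine curves, so again $\dim S-e(S)\geq3N$.
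\end{proof}

\section{Degenerating torsors}

Let $(C,w)$ be a point of $\Xbar_{g,c}$. We call a node \emph{ramified} if $w$ has nonzero residue there, and a nodal tail \emph{trivial} if $w$ vanishes on it. On a nodal tail we have $w=u\,dz/z$ with $u=au^p$. So a nodal tail is either trivial or has a ramified node, and the second case only occurs for $a=1$. Attaching a trivial nodal tail, and identifying two points with residues $\pm b$ for $b\in\bb F_p^\times$, define finite maps
\[
\delta\colon\Xbar_{g-1,(c,0)}\to\Xbar_{g,c},\qquad\rho\colon\Xbar_{g-1,(c,b,-b)}\to\Xbar_{g,c}.
\]

\subsection{Local triviality along the boundary}

The boundary of $\Xbar_{g,c}$ is far from having normal crossings. We show that along $\delta$ and $\rho$, the complex $\ca G$ behaves as if it did.

\begin{proposition}\label{prop:local}
Let $\xi\colon\Xbar'\to\Xbar_{g,c}$ be a composite of maps $\delta$ and $\rho$, and let $j\colon X'\to\Xbar'$ be the interior. Then $\bar\pi^*K\to\ca G$ is an isomorphism along $X'$, and $\xi^*\ca G\to Rj_*j^*\xi^*\ca G$ is an isomorphism.
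\end{proposition}

\begin{proof}
The pullback of $K$ to $X'$ has constant cohomology sheaves. So by d\'evissage we may assume that $\xi$ is $\delta$ or $\rho$. Fix a $k$-point of $\Xbar'$, with image $(C,w_0)$. Let $R$ be the completed local ring of $\Xbar_{g,c}$ there, and $w$ the universal form.

Let $U\subset C$ be the complement of the distinguished tail or node. Let $V$ be a small open neighbourhood of that tail or node, so that $U\cap V$ is smooth, affine and unmarked. Let $\q$ be the smoothing parameters of the one or two nodes of $V$. The equation $u=au^p$ for a residue is \'etale, so $R'=R/(\q)$ is the completed local ring of $\Xbar'$. We have
\begin{equation}\label{eq:V}
H^1(V,T_V)=H^1(V,\omega)=0,\qquad\Car\colon H^0(V,\omega)\to H^0(V^{(p)},\omega)\text{ is onto.}
\end{equation}
For $\rho$, this holds because $V$ is affine and $\Car$ is surjective at a node. For $\delta$, it holds because the normalized tail is a line with three special points, and $H^0(V,\omega)$ is the sum of $k\,dz/z$ and the forms on a smooth affine curve. In particular, the deformations of $V$ have hull $k[[\q]]$.

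\emph{Step 1: changing the deformation of $V$.} Consider a formal deformation of $(C,w_0)$ over a complete local ring $A$. Suppose that its form is $\lambda\theta$ on $V$, where $\lambda\in A$, and where $\theta$ is nowhere zero on $U\cap V$ and satisfies
\begin{equation}\label{eq:theta}
\Car\theta=a\lambda^{p-1}\theta^{(p)}.
\end{equation}
Let $J\subset A$ be a proper ideal and $\ca V$ another deformation of $V$, identified with the given one modulo $J$. We claim that there is a deformation of $(C,w_0)$ which is unchanged modulo $J$, is unchanged on $U$, and restricts to $(\ca V,\lambda\theta')$ on $V$, with $\theta'\equiv\theta\bmod J$.

By \eqref{eq:V}, successive approximation lifts $\theta\bmod J$ to a solution $\theta'$ of \eqref{eq:theta} on $\ca V$. Lift the gluing on the smooth affine curve $U\cap V$ arbitrarily. Suppose that $\theta'\equiv\theta\bmod J^r$ there. By \eqref{eq:theta}, the difference is killed by $\Car$ modulo $J^{r+1}$, so it is congruent to an exact form $d\eta$ with $\eta\equiv0\bmod J^r$. Change the gluing by an automorphism which is given by the vector field $\eta/\theta$ modulo $J^{r+1}$. Then $\theta'\equiv\theta\bmod J^{r+1}$. In the limit the two forms agree, which proves the claim.

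\emph{Step 2: a blow-up.} By \eqref{eq:V}, the forms on the universal formal deformation of $V$ make up a topologically free $R$-module. Let $I\subset R$ be the ideal generated by the coordinates of $w$. It does not change when $V$ shrinks, since restriction of forms is injective on the closed fibre. Over a quotient domain of $R$, a form which is nonzero on a component of the generic fibre is nonzero on the formal neighbourhood of any smooth point in the closure of that component. Therefore $X_{g,c}$ is the locus in $\Spec R$ where $I$ and all the smoothing parameters are nonzero. The same holds for $X'$ in $\Spec R'$, with $\q$ omitted.

Let $Y$ and $Y'\subset Y$ be the blow-ups of $\Spec R$ and $\Spec R'$ in $I$. Let $y\in Y$ be a closed point, $A=\widehat{\ca O}_{Y,y}$, and $\lambda$ a generator of $IA$. Then $w=\lambda\theta$ on $V$, and \eqref{eq:theta} holds since $\lambda$ is not a zero divisor. The coordinates of $\theta$ are the homogeneous coordinates of the blow-up. So its reduction $\theta_0$ is nonzero and determines $y$.

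The form $\theta_0$ is nonzero on each component of $U\cap V$. For $\rho$ this is clear, since the residue is nonzero. For $\delta$, it would otherwise be nonzero on the tail. Then \eqref{eq:theta} would force $\lambda$ to be a unit, although $w_0$ vanishes on the tail. After shrinking $V$, we may thus assume that $\theta_0$ has no zero on $U\cap V$.

\emph{Step 3: a product decomposition.} Apply Step 1 over $A$, with $J=(\q)$ and $\ca V$ the trivial deformation. We get a map $R'\to A$ under which $I$ generates $(\lambda)$, hence a map $\Spec A\to Y'$. Modulo $(\q)$, it agrees with the natural map to $Y$. So $y\in Y'$, and with $A'=\widehat{\ca O}_{Y',y}$ we obtain a surjection $A'[[\q]]\to A$.

Now apply Step 1 over $A'[[\q]]$ to the constant extension of the family over $A'$, with $J=(\q)$ and $\ca V$ the versal deformation. We get a map $A\to A'[[\q]]$, which preserves the ideal $(\q)$ and is the natural surjection modulo $(\q)$. So it is surjective. A surjective endomorphism of a noetherian ring is bijective, hence $A\simeq A'[[\q]]$. By construction, this isomorphism preserves $I$ and the ideal of each smoothing parameter.

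\emph{Step 4: conclusion.} Let $\ca G_Y$ be the direct image of $\Lambda$ from $X_{g,c}$ to $Y$. By Step 3, at each closed point this open immersion is formally the product of $X'\subset Y'$ with $\bb G_m^r\subset\bb A^r$, where $r=1$ or $2$. By regular base change, $\ca G_Y$ agrees with $K$ along $X'$, and $\ca G_Y|_{Y'}$ is the direct image of its restriction to $X'$. Since $Y$ and $Y'$ have the same closed points, proper base change gives
\[
\ca G_{(C,w_0)}=R\Gamma(Y,\ca G_Y)=R\Gamma(Y',\ca G_Y)=R\Gamma(X'\times_{\Xbar'}\Spec R',\xi^*\ca G),
\]
as claimed. (As usual, we argue with $\bb Z/\ell^m\bb Z$-coefficients and pass to the limit.)
\end{proof}

\subsection{Torsors with many ramification points}

Let $\ca R$ be the cone of $\Lambda\to R\pi_*\Lambda$. For a complex $\ca K$ on $\M_{g,n}$ with constant cohomology sheaves, we put
\[
\Ht^i(g,c;\ca K)=H^i(\M_{g,n},\ca R\otimes\ca K),\qquad\Ht^i(g,c)=\Ht^i(g,c;\Lambda).
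\]
Our goal is to show that these groups vanish for large $g$.

\begin{proposition}\label{prop:residues}
If $c\neq0$, then $\Ht^i(g,c)=0$ for $i<|c|/2$.
\end{proposition}

\begin{proof}
Here $\pi$ is finite and flat, so $\pi_*\Lambda=\Lambda\oplus\ca R$. By Poincar\'e duality on $X_{g,c}$ and $\M_{g,n}$, we must show that $H^{2d-i}_c(\M_{g,n},\ca R)=0$. By the Leray spectral sequence over $\M_g$, it suffices to prove that $H_c^{2n-i}(\Conf_nC,\ca R)=0$ for every smooth curve $C$ and all $i<|c|/2$. Here $\Conf_nC$ is the space of $n$ distinct points of $C$.

By Lemma \ref{lem:forms}, over $\Conf_nC$ the map $\pi$ is topologically the pullback of $p\colon\ca J_C\to\ca J_C$ along $(P_j)\mapsto\sum c_jP_j$. So $\ca R$ restricts to a sum of local systems $L^c=\boxtimes_jL^{\otimes c_j}$, where $L$ has rank one and order $p$ on $C$. By duality again, it is enough to show that
\[
H^i(\Conf_nC,L^c)=0\quad\text{for }i<|c|/2.
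\]
We prove this for all $c\in\bb F_p^n$, by induction on $n$. The complement of $\Conf_nC$ in $\Conf_{n-1}C\times C$ is a disjoint union of copies of $\Conf_{n-1}C$. On each of them $L^c$ restricts to some $L^{c'}$ with $|c'|\geq|c|-2$. In the Gysin sequence
\[
H^i(\Conf_{n-1}C\times C,L^c)\to H^i(\Conf_nC,L^c)\to\bigoplus H^{i-1}(\Conf_{n-1}C,L^{c'})(-1),
\]
the last term vanishes by induction. So does the first, by the K\"unneth formula, since $H^0(C,L^{\otimes c_n})=0$ when $c_n\neq0$.
\end{proof}

\subsection{Trivial tails carry the cohomology}

Let $W\subset\Xbar_{g,c}$ be the image of $\delta$. Let $\ca G_!$ and $K_!$ be the extensions by zero of the restrictions of $\ca G$ and $K$ to the complements of $W$ and $D$.

Taking augmented alternating cochains on the set of trivial nodal tails gives a resolution
\begin{equation}\label{eq:resolution}
\ca G_!\simeq[\ca G^0\to\ca G^1\to\ca G^2\to\cdots].
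\end{equation}
Here $\ca G^0=\ca G$, and $\ca G^s$ is a direct summand of $\delta^s_*\delta^{s*}\ca G$, where $\delta^s$ attaches $s$ trivial nodal tails. The summand is cut out by permutations and automorphisms of the tails. There is a similar resolution of $K_!$, whose pullback maps to \eqref{eq:resolution}. By Proposition \ref{prop:local}, we obtain a spectral sequence with
\begin{equation}\label{eq:ss}
E_1^{0,t}=\Ht^t(g,c),\qquad E_1^{s,t}\text{ a direct summand of }\Ht^t(g-s,(c,0^s);K).
\end{equation}
It converges to the cohomology of the cone of $R\Gamma(\Mbar_{g,n},K_!)\to R\Gamma(\Xbar_{g,c},\ca G_!)$.

\begin{proposition}\label{prop:trivial}
Let $N\geq1$ and $g\geq4p^4N^2+2N$. Then $H^i(\Mbar_{g,n},K_!)$ and $H^i(\Xbar_{g,c},\ca G_!)$ vanish for $i<N$.
\end{proposition}

\begin{proof}
Put $g_1=4p^4N^2$, and assume at first only that $g\geq g_1$. Discarding the terms with $s>N$ in \eqref{eq:resolution} does not change cohomology in degrees below $N$, on any closed substack. Let $\ca P$ be the image under $R\bar\pi_*$ of the truncated complex. By Proposition \ref{prop:local} and Lemma \ref{lem:depth}, $R\bar\pi_*\ca G^s[-s]$ is a summand of the direct image of a complex of depth at least $d-s-1$ on $\M_{g-s,n+s}$. The map from this stack to $\Mbar_{g,n}$ is quasi-finite. By Torelli's theorem, its map to $\ca A_g^*$ has fibres of dimension $n+s$. So by (D2), $\ca P$ has depth at least $d-N-1$, and $R\sigma_*\ca P$ has depth at least $3g-2N-4\geq2g$. By Theorem \ref{thm:lefschetz}, the map
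\begin{equation}\label{eq:inj}
H^i(\Xbar_{g,c},\ca G_!)\to H^i(\bar\pi^{-1}D,\ca G_!)
\end{equation}
is injective for $i<N$. The same argument applies to $K_!$, which vanishes on $D$. So $H^i(\Mbar_{g,n},K_!)=0$ for $i<N$. If $a=0$, then $\bar\pi^{-1}D=W$ and we are done.

Let $a=1$. We prove the vanishing for all types with $g\geq g_1$ and $2g+|c|\geq2g_1+4N$, by descending induction on $|c|$. If $|c|\geq2N$, it follows from the case of $K_!$, by \eqref{eq:ss} and Proposition \ref{prop:residues}. Otherwise $g>g_1+N$. Let $W'$ be the closed locus of curves with a nontrivial nodal tail. Since $\bar\pi^{-1}D=W\cup W'$, the target of \eqref{eq:inj} is $H^i(W',\ca G_!)$.

To each point of $\Xbar_{g,c}$, attach the simplicial complex whose simplices are the nonempty sets of ramified nodes whose removal leaves the curve connected. The alternating cochains of these complexes form a complex of sheaves $\ca F^\bullet$, in which $\ca F^{s-1}$ is a summand of the sum of the $\xi_*\Lambda$, for $\xi$ a composite of $s$ maps $\rho$. The nodes of the nontrivial nodal tails span a simplex. Hence $\Lambda\to\Lambda_{W'}$ factors through $\ca F^\bullet$ in the derived category, and \eqref{eq:inj} factors through $H^i(\Xbar_{g,c},\ca F^\bullet\otimes\ca G_!)$.

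Let $\xi\colon\Xbar_{g-s,c'}\to\Xbar_{g,c}$ be such a composite, with $1\leq s\leq N$. The preimage of $W$ is the corresponding locus in $\Xbar_{g-s,c'}$. So by Proposition \ref{prop:local}, $\xi^*\ca G_!$ is an iterated extension of complexes $\ca G_![-t]$ with $t\geq0$. Since $|c'|=|c|+2s$, it has no cohomology in degrees below $N$ by induction. The same then holds for $\ca F^\bullet\otimes\ca G_!$, so the injective map \eqref{eq:inj} is zero.
\end{proof}

\section{Stability}

\subsection{Passing through supersingular tails}\label{sec:tails}

Choose a connected curve $\mathsf M$, \'etale over $\Mbar_{1,1}$, which contains a nodal cubic and a supersingular curve $E_0$, and on which the Hodge bundle is trivialized. A suitable open subset of a modular curve will do. Let $h$ be the Hasse invariant, which has simple zeros by Igusa's theorem. Tails with a form are parametrized by the curve
\[
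\mathsf T=\{hu=au^p\}\subset\mathsf M\times\bb A^1,
\]
which is singular only where $h=u=0$. Let $\mathsf T_0$ be the component $u=0$, and $\mathsf T_1$ the other component through $o=(E_0,0)$. If $a=0$, then $\mathsf T_1$ is the line over $E_0$. If $a=1$, it is finite over $\mathsf M$, so it contains a nontrivial nodal tail. Let $\mathsf O\subset\mathsf T$ be the open set where both $\mathsf T$ and the tail are smooth.

Fix a type $(g,c)$ and an integer $m\leq g-2$. For $I\subset\{1,\dots,m\}$, let $\mathsf T_I\subset\mathsf T^m$ be the product whose $j$-th factor is $\mathsf T_1$ if $j\in I$ and $\mathsf T_0$ otherwise. Put $\M'=\M_{g-m,n+m}$ and $X'=X_{g-m,(c,0^m)}$. Attaching tails at the last $m$ points $Q_1,\dots,Q_m$ gives a map
\[
\tau\colon X'\times\mathsf T^m\to\Xbar_{g,c}.
\]
\'Etale-locally, $\tau$ is the inclusion of the zero locus of $m$ smoothing parameters $q_j$. Since $X'\times\mathsf O^m$ is smooth of the expected dimension, $\Xbar_{g,c}$ is smooth along it, and the $q_j$ are part of a system of coordinates. Therefore
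\begin{equation}\label{eq:good}
\bar\pi^*K\to\ca G\text{ is an isomorphism along }X'\times\mathsf O^m.
\end{equation}
There, both complexes are pulled back from the complex $\ca T=\bigotimes\ca T_j$ on $\M'$, where $\ca T_j$ is the direct image of $\Lambda$ from the punctured tangent line at $Q_j$. Restriction to $X'\times\{t\}$, for $t\in\mathsf T_I\cap\mathsf O^m$, thus defines a map
\[
r_I\colon H^i(X_{g,c})=H^i(\Xbar_{g,c},\ca G)\to H^i(X',\pi^*\ca T).
\]
By the K\"unneth formula, it does not depend on $t$. For an arbitrary point $t\in\mathsf T_I$, it is the composite of restriction to $X'\times\{t\}$ with the generization map $\tau^*\ca G|_{X'\times\{t\}}\to\pi^*\ca T$ towards a geometric generic point of $\mathsf T_I$.

\begin{lemma}\label{lem:many}
If $|I|\geq i+2$, there is a linear map $s_I\colon H^i(X_{g,c})\to H^i(\M',\ca T)$ such that $\pi^*\circ s_I=r_I$, and such that $s_I\circ\pi^*$ is the restriction map of Fact \ref{fact:harer}.
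\end{lemma}

\begin{proof}
Suppose $a=1$, and choose $t\in\mathsf T_I$ with all tails nodal. Then $\tau(-,t)$ factors through a composite $\xi\colon\Xbar_{g-|I|,c'}\to\Xbar_{g,c}$ of maps $\rho$, with $|c'|\geq2|I|$. By Propositions \ref{prop:local} and \ref{prop:residues}, the pullback
\[
H^i(\Mbar_{g-|I|,n+2|I|},K)\to H^i(\Xbar_{g-|I|,c'},\xi^*\ca G)
\]
is an isomorphism, where $K$ is restricted from $\Mbar_{g,n}$. We define $s_I$ by applying $\xi^*$, inverting this isomorphism, restricting to $\M'$ and generizing.

Suppose $a=0$, and choose $t\in\mathsf T_I\cap\mathsf O^m$. The map $\tau(-,t)$ extends to the cone $\widehat X'\to\M'$ obtained by adding the zero section to $X'$. Near its image, every curve consists of a smooth main component and some of the $m$ tails, which lie in $\mathsf O$. By \eqref{eq:good} for these fewer tails, the cone of $\bar\pi^*K\to\ca G$ is supported where $w$ vanishes on the main component. On that locus, $w$ is still nonzero near the tails indexed by $I$, so these remain attached and supersingular. The other tails are ordinary, so $w$ vanishes on them. Hence the locus has dimension at most $d-|I|$. Both $\bar\pi^*K$ and $\ca G$ have depth at least $d$. By (D4), the cone lies in degrees $\geq|I|-1>i$. So
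\[
H^i(\widehat X'\times\{t\},\ca G)=H^i(\widehat X',\ca T)=H^i(\M',\ca T),
\]
the last equality by contraction, and restriction defines $s_I$.
\end{proof}

\begin{lemma}\label{lem:difference}
Let $I,J\subset\{1,\dots,m\}$ be disjoint, with $|J|>i$. Then
\[
\sum_{J'\subset J}(-1)^{|J'|}\,r_{I\cup J'}=0\quad\text{on }H^i(X_{g,c}).
\]
\end{lemma}

\begin{proof}
We first describe $\Xbar_{g,c}$ near a point of $X'\times\{o\}^m$. Extend the Hasse invariant $h_j$ and the linear coordinate $u_j$ of the $j$-th tail from the divisor $q_j=0$ to the ambient affine bundle. Among the $g$ equations, the one indexed by $u_j$ is $h_ju_j-au_j^p$ modulo $q_j$. So it has the form
\[
x_ju_j+q_jy_j=0,\qquad x_j=h_j-au_j^{p-1},
\]
for some function $y_j$. Let $\widetilde X$ be the zero locus of the other $g-m$ equations, chosen to lift those of $X'$. The fibre of $(q,x,u)\colon\widetilde X\to\bb A^{3m}$ over the origin is $X'$, which is smooth of the expected dimension. Hence this map is smooth.

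On $X'$, the function $y_j$ is a unit times $w(Q_j)$. To see this, smooth the $j$-th node to first order, as $zz'=q_j$ with $q_j^2=0$, where $z$ is a coordinate on $E_0$. On $E_0\setminus\{0\}$, the form becomes $q_j\eta$, where $\eta$ has polar part $-w(Q_j)\,dz/z^2$. So $y_j$ is the coordinate of $\Car\eta$. Now $H^0(E_0,\omega(2\cdot0))=H^1_{\rm dR}(E_0)$, and $\Car$ maps this space onto $H^0(E_0^{(p)},\omega)$. Its kernel is $H^0(E_0,\omega)$ since $E_0$ is supersingular. This proves the claim.

By Lemma \ref{lem:smooth}, the functions $y_j$ which vanish at our point extend $(q,x,u)$ to part of a system of coordinates on $\widetilde X$. So $\Xbar_{g,c}$ is locally smooth over a product of $m$ normal varieties, each of the form $\{xu+qy=0\}$ or $\{xu+q=0\}$, compatibly with the divisors $q_j=0$.

Let $\ca G_j$ be the pullback by $\tau$ of the direct image of $\Lambda$ from $\{q_j\neq0\}$. This is defined globally, on the \'etale neighbourhood where the $m$ branches of the boundary are labelled. By the K\"unneth formula, near $X'\times\{o\}^m$ we have $\tau^*\ca G=\bigotimes\ca G_j$. Moreover $\ca H^0\ca G_j=\Lambda$ by normality, and $\ca G_j=\pi^*\ca T_j$ wherever the $j$-th coordinate lies in $\mathsf O$. Generizing that coordinate along $\mathsf T_0$ or $\mathsf T_1$ gives two maps
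\[
e_{j,0},\,e_{j,1}\colon\ca G_j|_{X'\times\{o\}^m}\to\pi^*\ca T_j.
\]
Each $r_I$ is restriction to $X'\times\{o\}^m$, followed by the corresponding tensor product of these maps. Up to sign, the alternating sum is therefore induced by a tensor product whose factors for $j\in J$ are $e_{j,1}-e_{j,0}$. Each such factor vanishes on $\ca H^0\ca G_j$, so it factors through the truncation of $\ca G_j$ in degrees $\geq1$. The tensor product thus factors through a complex in degrees $\geq|J|$, which has no cohomology in degree $i$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{theorem}\label{thm:main}
Let $(g,c)$ be a type with $g\geq5p^4(i+2)^2$. Then $\Ht^j(g,c)=0$ for all $j\leq i$. In particular, $H^i(\M_{g,n})\to H^i(X_{g,c})$ is an isomorphism.
\end{theorem}

\begin{proof}
Fix $N\geq2$ and put $\gamma_i=4p^4N^2+2N+3N(i+1)$. We show by induction on $i$, for $-1\leq i\leq N-2$, that $\Ht^j(g,c)=0$ for all $j\leq i$ and all types with $g\geq\gamma_i$. This suffices, since $\gamma_{N-2}\leq5p^4N^2$.

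For $g\geq\gamma_{-1}$ and $j<N$, the pullback $H^j(\M_{g,n})\to H^j(X_{g,c})$ is injective. This follows from Fact \ref{fact:harer} and Lemma \ref{lem:many}, with $m=|I|=j+2$. It settles the case $i=-1$, and reduces the inductive step to the surjectivity of the pullback in degree $i$.

We make two observations. First, let $(g',c')$ be a type with $g'\geq\gamma_{i-1}$. Let $\ca K$ be a complex in nonnegative degrees, with constant cohomology sheaves and $\ca H^0\ca K=\Lambda$. By the induction hypothesis,
\begin{equation}\label{eq:coeff}
\Ht^t(g',c';\ca K)=0\ \text{ for }t<i,\qquad\Ht^i(g',c';\ca K)=\Ht^i(g',c').
\end{equation}
Second, suppose $g'\geq\gamma_{i-1}+i+1$, and consider the spectral sequence \eqref{eq:ss} for $(g',c')$. Its abutment vanishes in degree $i$ by Proposition \ref{prop:trivial}. By \eqref{eq:coeff}, only the first differential out of the term $(0,i)$ can be nonzero. So restriction along $\delta$ is an injection
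\[
\Ht^i(g',c')\hookrightarrow\Ht^i(g'-1,(c',0);K)=\Ht^i(g'-1,(c',0)).
\]

Now let $g\geq\gamma_i$ and $m=2i+2$, with the notation of \S\ref{sec:tails}. Composing $m$ such injections, and using \eqref{eq:coeff} again, we obtain an injection
\begin{equation}\label{eq:final}
\Ht^i(g,c)\hookrightarrow\Ht^i(g-m,(c,0^m);\ca T).
\end{equation}
It sends the image of a class $\alpha\in H^i(X_{g,c})$ to the image of $r_\emptyset(\alpha)$.

We claim that $r_I(\alpha)$ lies in $\pi^*H^i(\M',\ca T)$ for every $I$. For $|I|\geq i+2$, this is Lemma \ref{lem:many}. For smaller $I$, there is a set $J$ of size $i+1$ disjoint from $I$, so the claim follows from Lemma \ref{lem:difference} by descending induction on $|I|$. Taking $I=\emptyset$ and using \eqref{eq:final}, we see that $\alpha$ maps to zero in $\Ht^i(g,c)$. So it comes from $\M_{g,n}$.
\end{proof}

\begin{corollary}\label{cor:main}
Theorems \ref{thm:intro} and \ref{thm:introlog} and Corollary \ref{cor:count} hold.
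\end{corollary}

\begin{proof}
For $n\geq1$, the isomorphisms follow from Theorem \ref{thm:main} and Lemmas \ref{lem:forms} and \ref{lem:fourier}. For $n=0$, the cone of the pullback map is a direct summand of the one for $n=1$, because $\Lambda$ is a summand of its direct image along the universal curve. The description of the stable ring is then Fact \ref{fact:harer}.

The $\bb F_q$-points of $\M_g(\mu_p)$ are the curves over $\bb F_q$ with a rational point of order $p$ on their Jacobian. This stack is homeomorphic to a smooth one of dimension $d=3g-3$. So by Poincar\'e duality, it has the same compactly supported cohomology as $\M_g$ in degrees $\geq2d-i$, compatibly with Frobenius. By the trace formula and Deligne's bounds on weights, the two weighted point counts differ by $O_{g,p}(q^{d-(i+1)/2})$. Corollary \ref{cor:count} follows on dividing by the weighted count of $\M_g(\bb F_q)$.
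\end{proof}

\begin{remark}
The stable range depends on $p$ only through Lemma \ref{lem:gain}, and we do not expect this dependence to be necessary. We do not treat groups of order $p^2$ or more. For $\mu_p^2$, for instance, the regluing in Proposition \ref{prop:local} would have to match two forms with a single vector field.
\end{remark}

\end{document}
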